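\documentclass[11pt, leqno]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{float}
\usepackage{tikz}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\def\Z{\mathbb Z}
\def\R{\mathcal R}
\def\D{\mathcal D}
\def\M{\mathcal M}
\def\AA{\mathcal A}
\def\p{\mathfrak p}

\begin{document}

\title{INDEPENDENT SUBLINKS}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The invariants of tied links record the polynomials of all the sublinks of a link. We prove that, for the Jones polynomial, these data are independent. There is a universal product $h$ of cyclotomic polynomials such that, starting from any link, one can add arbitrary multiples of a power of $h$ to the Jones polynomials of all its sublinks, separately and without leaving its concordance class. The same holds for Kauffman bracket skein classes of tangles in every oriented $3$--manifold. It follows that the $n$ coefficients of the invariant $\theta$ of $n$--component links are algebraically independent, and that the wrapping number conjecture of Hoste and Przytycki is false.
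\end{abstract}

\maketitle

\section*{Introduction}

Aicardi and Juyumaya \cite{AJ} enriched links with ties between their components, and defined a polynomial $\mathcal F$ for the resulting objects. Invariants of this kind turned out to be stronger than the Homflypt polynomial on classical links \cite{cjkl}. The reason was found by Lickorish \cite[Appendix B]{cjkl} and by Poulain d'Andecy and Wagner \cite{pw}: they are assembled from the linking numbers and the polynomials of all the sublinks. The same is true of the invariant $\theta$ of Goundaroulis and Lambropoulou \cite{gl}, which plays the role of the Jones polynomial in this theory. To know how much the ties really add, one must therefore know which relations hold among the polynomials of the sublinks of a link.

For the Alexander polynomial, a link and its sublinks are related by the Torres formula \cite{to}. For the Jones polynomial $V$ there are constraints at a few roots of unity. In the other direction, Eliahou, Kauffman and Thistlethwaite \cite{ekt} found families of links with knotted components and with the Jones polynomial of an unlink. Even for one component, to describe the possible values of $V$ is a problem of Jones \cite[Problem 1.2]{oh}; see \cite{abf, ef} for results modulo integers.

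\smallbreak

We show that all the relations among sublinks are concentrated at finitely many roots of unity. There is one polynomial $h=(t^M-1)^N$ with the following property. Given a link $L$ with $n$ components and $c$ crossings, and arbitrary $g_S\in\Z[t^{\pm1}]$ indexed by the nonempty sets $S$ of components, there is a link $L'$ concordant to $L$ such that
$$
V(L'_S)=V(L_S)+t^{(|S|-1)/2}\,h^{2(c+n)}\,g_S\qquad\text{for all $S$.}
$$
This is a case of Theorem \ref{main}, which concerns the Kauffman bracket skein classes of all the subtangles of a tangle in an arbitrary oriented $3$--manifold. So the ties add as much as they possibly could (Corollary \ref{theta}). Moreover, the skein class of a link need not retain any trace of the complexity of its components, which disproves the wrapping number conjecture of Hoste and Przytycki \cite{hp} (Corollary \ref{wrap}). Our results concern the Jones specialization. We have not been able to prove them for the full polynomial $\mathcal F$; see the last remark of the paper.

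\smallbreak

The proof builds tangles which perform exact arithmetic on skein classes. Several of its ingredients come from elsewhere. The calculus of bands is that of Yamada \cite{ya} and of Fendley and Krushkal \cite{fk}, applied to ribbon surfaces in the spirit of Eisermann \cite{ei}. Twisting a band to control a polynomial goes back to Kinoshita and Terasaka \cite{kt} and to Kanenobu \cite{ka}. Tangles which become trivial when any one of several bands is removed are familiar from finite type theory \cite{ha}. Gadgets realizing prescribed weights are a standard tool in the complexity theory of the Tutte polynomial \cite{gj}. Here the weights must be realized exactly, with $t$ an indeterminate, and the spectral radius formula of Berkovich \cite{be} shows that this is possible.

\smallbreak

The plan is the following. Section 1 states Theorem \ref{main} and derives its consequences. Section 2 sets up the calculus of ribbon diagrams. In Section 3 we introduce the cells, which carry a rational function, and two operations on them. Section 4 shows that these operations produce all the functions we need (Proposition \ref{ring}). In Section 5 we obtain the switches (Theorem \ref{switch}), which turn linear combinations of bands into actual tangles, and we prove Theorem \ref{main}.

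\section{Sublinks and band moves}

Let $Y$ be an oriented $3$--manifold. A {\it tangle} is a framed, compact, properly embedded $1$--manifold $T\subset Y$; links are included. We denote by $\langle T\rangle$ its class in the Kauffman bracket skein module of $Y$ relative to $\partial T$, over $\Z[A^{\pm1}]$. If $S$ is a set of components of $T$, then $T_S$ is their union.

\smallbreak
\noindent{\bf Notation.} We put
$$
t=A^{-4},\qquad q=-t,\qquad \delta=-A^2-A^{-2},\qquad Q=\delta^2=t+2+t^{-1},\qquad R=\Z[t^{\pm1}].
$$

\begin{definition}\rm
A {\it band move} on $T$ is the surgery along an embedded band which meets $T$ only in its two ends; no condition on orientations is imposed. We write $T\le T'$ if $T'$ is obtained by adding to $T$ a split collection of $k$ trivial circles, and joining all of them to $T$ by means of $k$ bands.
\end{definition}

If $T\le T'$, the components of $T$ and $T'$ correspond to each other, and the two tangles are ribbon concordant.

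\begin{theorem}\label{main}
There is a polynomial $h=(t^M-1)^N$, with $M,N\ge1$, having the following property. Let $T$ be a tangle with $n$ components in an oriented $3$--manifold $Y$. For each nonempty set $S$ of components, let $X_{S,1},X_{S,2},\dots$ be finitely many tangles, each obtained from $T_S$ by at most $u$ band moves. Then there are integers $e_{S,j}$ such that, for every choice of $g_{S,j}\in R$, there is a tangle $T'\ge T$ with
$$
\langle T'_S\rangle=\langle T_S\rangle+h^{u+n}\sum_j g_{S,j}\,A^{e_{S,j}}\langle X_{S,j}\rangle\qquad\text{for all $S$.}
$$
If $T$ is an oriented link in $S^3$, then $T'$ has the same framings and linking numbers as $T$.
\end{theorem}

The proof occupies Sections 2--5. We first draw some consequences.

\subsection{Links in the sphere}

\begin{corollary}\label{sphere}
Let $L$ be an oriented link with $n$ components, having a diagram with $c$ crossings. For every family $g_S\in R$ there is a link $L'\ge L$ such that
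$$
V(L'_S)=V(L_S)+t^{(|S|-1)/2}\,h^{2(c+n)}\,g_S\qquad\text{for all $S\ne\emptyset$.}
$$
In particular, the $2^n-1$ functions $L'\mapsto V(L'_S)$ are algebraically independent over $\mathbb Q(t^{1/2})$ on every concordance class.
\end{corollary}

\begin{proof}
Smoothing all the crossings of $L_S$ and fusing the resulting circles turns $L_S$ into an unknot $X_S$ by at most $2c+n$ band moves. Apply Theorem \ref{main}. Since the writhes of the sublinks do not change, we can add to $V(L_S)$ every $R$--multiple of $A^{e}h^{2(c+n)}$, for some integer $e$. The Jones polynomial of a link with $|S|$ components lies in $t^{(|S|-1)/2}R$, so $A^e$ lies there too. Finally, a nonzero polynomial does not vanish on a product of infinite sets.
\end{proof}

We now turn to the ties. For a partition $\pi$ of the components of $L$, let $V(\pi L)$ be the product of the Jones polynomials of its blocks, and let $\nu(\pi)$ be the sum of the linking numbers between components in different blocks. By \cite[(1.1)]{gl},
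$$
\theta(L)=\sum_{k=1}^n E_k\,\theta_k(L),\qquad \theta_k(L)=\delta^{k-1}\sum_{\pi\text{ with $k$ blocks}}t^{2\nu(\pi)}V(\pi L),
$$
where $E_k=(E^{-1}-1)\cdots(E^{-1}-k+1)$ and $E$ is an indeterminate. Knowing $\theta$ is the same as knowing $\theta_1=V,\theta_2,\dots,\theta_n$.

\begin{corollary}\label{theta}
On every concordance class of links with $n$ components, the invariants $\theta_1,\dots,\theta_n$ are algebraically independent over $\mathbb Q(t^{1/2})$.
\end{corollary}

\begin{proof}
The linking numbers are constant on the class, and by Corollary \ref{sphere} we may treat the $V(L_S)$ as independent variables. Let $S_k=\{k,\dots,n\}$. The variable $V(L_{S_k})$ occurs in $\theta_k$. It does not occur in $\theta_j$ for $j>k$, because a partition with $j$ blocks has no block with $n-k+1$ elements. The Jacobian matrix with respect to these $n$ variables is therefore triangular, with nonzero diagonal.
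\end{proof}

\subsection{Links in the solid torus}

The skein module of the solid torus is free on the powers of the core $\mathsf z$. The {\it wrapping number} of a link is the least number of points in which it meets a meridian disc. It is at least the degree in $\mathsf z$ of the skein class, and the conjecture of Hoste and Przytycki \cite{hp} asserts that the two numbers are equal.

\begin{corollary}\label{wrap}
For every $k\ge 1$ there is a link with two components in the solid torus whose wrapping number is at least $2k$, and whose skein class is $\delta^2$, the class of the trivial link.
\end{corollary}

\begin{proof}
Let $T$ be the trivial link with two components. By band moves, its first component can be turned into $2k$ parallel copies of the core. Theorem \ref{main} gives a link $T'$ with $\langle T'\rangle=\delta^2$, whose first component has a class of degree $2k$. That component alone has wrapping number at least $2k$.
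\end{proof}

\begin{remark}\rm
Every Temperley--Lieb diagram is obtained from the trivial string link by band moves. So Theorem \ref{main} also says that the brackets of string links on $n$ strands fill a whole congruence class $1+h^{k}\Lambda$, where $k$ depends on $n$ and $\Lambda$ is spanned over $R$ by the diagrams, rescaled by powers of $A$. The brackets of all the proper sub--string links can be kept trivial at the same time.
\end{remark}

\section{Ribbon diagrams}

A {\it ribbon diagram} consists of finitely many disjoint discs and finitely many disjoint bands in a ball. Each end of a band is attached to the edge of a disc or to the boundary of the ball; in the second case the band is a {\it leg}. Bands may cross over one another, may carry half twists, and may {\it pierce} discs, i.e.\ pass transversally through their interior. Nothing passes through a band.

The edge of this immersed surface is a tangle. We give it the blackboard framing, except that each half twist comes with the curl which makes it invisible once the band is cut. The {\it value} of the diagram is $\delta^{-\chi}$ times the bracket of this tangle, where $\chi$ is the number of discs minus the number of bands other than legs. We compute over $\mathbb Q(A)$.

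\subsection{The rules}

On the two edges of a band we have $1=f+e/\delta$, where $e$ is the cup--cap and $f$ is the second Jones--Wenzl projector. We call the band {\it on} in the first term and {\it off} in the second. A {\it rung} is an additional short band, which is on. The following local identities are standard consequences of recoupling theory \cite{kl, ya, fk}.

\begin{enumerate}
\item[R1] The value is the sum over the states, on or off, of all the bands. A band which is off may be deleted. A plane diagram with all its bands on has the value at $Q$ of the flow polynomial of its graph. Thus, among bands which are on, a loop gives the factor $Q-1$, a digon with a trivalent corner contracts with the factor $Q-2$, and a triangle of trivalent discs contracts with the factor $Q-3$. In any diagram, a state vanishes if it has a {\it bridge}: a band which is on and is the only thing crossing some sphere, at one place.

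\item[R2] A half twist in a band which is on gives the factor $q^{\pm1}$.

\item[R3] A crossing of two bands which are on equals $t$ times one smoothing, plus $t^{-1}$ times the other, minus a $4$--valent disc. Two parallel bands which are on split into three channels, as follows; in the second channel they fuse into one band.
$$
\begin{array}{l|ccc}
\text{trace of the projector}&1&Q-1&Q^2-3Q+1\\
\text{positive full twist}&t^{-4}&t^{-2}&t^{2}\\
\text{rung}&Q-2&Q-3&-1
\end{array}
$$

\item[R4] A band which is on and a single strand split into two channels. On them the positive full twist acts by $t^{-2}$ and $t$, and the rung acts by $Q-2$ and $-1$. A piercing is a full twist of the band with the edge of the disc. Hence, according to its sign,
$$
\text{piercing}=(Q-3)\cdot(\text{no piercing})+(t^{\pm1}-1)\cdot(\text{rung from the band to the disc}).
$$
\end{enumerate}

We record the states of the legs by the digits $1$ (on) and $0$ (off).

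\begin{lemma}\label{three}
Let $W$ be a diagram with three legs, in the states $\epsilon\in\{0,1\}^3$. Then $W$ equals $W(\epsilon)$ times a single disc carrying these legs, with $W(\epsilon)\in R$. If exactly one leg is on, then $W(\epsilon)=0$.
\end{lemma}

\begin{proof}
Remove the piercings, half twists and crossings by R2--R4, and then the inner bands by deletion and contraction. All the coefficients lie in $R$. A disc with a single leg on gives zero, so the legs which are on lie on one disc.
\end{proof}

\subsection{Good elements}

Let $\R$ be the ring obtained from $R$ by inverting $t^j-1$ for all $j\ge1$. The elements $Q-1$, $Q-2$, $Q-3$ and $q^j-1$, for $j\ne0$, are units of $\R$. So is
$$
\varsigma=(t-1)(Q-3).
$$
Until Theorem \ref{switch} is proved, we fix a maximal ideal $\p$ of $\R$, and we call {\it good} the elements of $\R\setminus\p$. Units are good, and so are products of good elements.

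\begin{lemma}\label{generic}
If $\Psi\in\R[\mathsf w^{\pm1}]$ has a good constant term, then $\Psi(t^k)$ is good for some $k\ne0$.
\end{lemma}

\begin{proof}
The reduction of $\Psi$ has finitely many roots in the field $\R/\p$, where $t$ has infinite order.
\end{proof}

\subsection{Guards}

The {\it guard} $G_k$ is shown in Figure \ref{fig}(a). A band $z$ ends at a disc $D_2$, which is joined to a disc $D_1$ by a band $m$. A band $x$ pierces $D_1$ and then $D_2$, with opposite signs; the rung coefficients in R4 are $t^{-1}-1$ at $D_1$ and $t-1$ at $D_2$. Between the two discs, $m$ makes $k$ positive full twists with a band $y$. Without these twists $x$ could be pulled out of the discs.

\begin{figure}[H]
\centering
\begin{tikzpicture}[thick,scale=.78,font=\small]
\draw (0,0) node[below]{$x$} -- (0,4.2);
\draw (2.5,0) node[below]{$y$} -- (2.5,4.2);
\draw (.4,.8) ellipse (.85 and .3);
\draw (.4,3.4) ellipse (.85 and .3);
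\fill (0,.8) circle (2pt);
\fill (0,3.4) circle (2pt);
\draw (.9,1.05) -- (.9,3.15);
\draw (.9,3.65) -- (.9,4.2) node[above]{$z$};
\draw[fill=white] (.6,1.8) rectangle (2.8,2.4);
\node at (1.7,2.1){$k$};
\node at (1.7,.8){$D_1$};
\node at (1.7,3.4){$D_2$};
\node at (.55,1.45){$m$};
\node at (1.2,-1){(a)};
\begin{scope}[xshift=5cm]
\draw (1.2,0) -- (0,1.3) -- (0,2.2) -- (.4,3.1) -- (1.2,4.1);
\draw (.8,2.2) -- (.4,3.1);
\draw (1.2,0) -- (1.6,1.3) -- (1.6,2.2) -- (1.2,4.1);
\draw (1.2,0) to[out=10,in=-10] (1.2,4.1);
\draw[fill=white] (-.3,1.3) rectangle (1.9,2.2);
\node at (.8,1.75){$G_k$};
\fill (1.2,0) circle (3pt) node[below]{$v_1$};
\fill (1.2,4.1) circle (3pt) node[above]{$v_2$};
\fill (.4,3.1) circle (3pt) node[left]{$w$};
\node at (.3,.55){$x$};
\node at (1.15,.85){$y$};
\node at (.9,2.65){$z$};
\node at (.55,3.75){$s$};
\node at (2.7,2){$d$};
\node at (1.2,-1){(b)};
\end{scope}
\begin{scope}[xshift=10.3cm]
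\draw (0,0) node[below]{$x$} -- (0,1.6);
\draw (2.8,0) node[below]{$z$} -- (2.8,4.2) node[above]{$s$};
\draw (0,1.6) -- (2.8,3);
\draw (0,1.6) -- (2.8,1.2);
\draw (0,1.6) -- (.5,3.3) -- (1.6,2.4);
\draw (0,1.6) to[out=140,in=180] (.5,3.3);
\fill (0,1.6) circle (3pt) node[below left]{$v$};
\draw[fill=white] (1.48,2.28) rectangle (1.72,2.52);
\node[draw,fill=white,inner sep=2pt] at (2.8,3){$W_1$};
\node[draw,fill=white,inner sep=2pt] at (2.8,1.2){$W_2$};
\node[draw,fill=white,inner sep=2pt] at (.5,3.3){$L_\pm$};
\node at (1.1,1.85){$b_1$};
\node at (1.4,1.1){$b_2$};
\node at (.5,2.5){$a$};
\node at (-.65,2.6){$a'$};
\node at (1.2,-1){(c)};
\end{scope}
\end{tikzpicture}
\caption{(a) The guard $G_k$. (b) The diagram $\Gamma_k$. (c) The block; the small square is a guard. Lines stand for bands.}\label{fig}
\end{figure}

\begin{lemma}\label{guard}
\begin{enumerate}
\item[(i)] If $x$ or $y$ is off, then $z$ is off and the guard has no effect.
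\item[(ii)] If $x,y,z$ are on, the guard is a Laurent polynomial in $t^k$, with coefficients defined over $\R$. Its constant term is $\varsigma$ times the diagram in which $z$ is attached to $x$ by a trivalent disc, while $y$ passes freely.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) In both cases the discs can be freed by an isotopy, and then $m$ and $z$ would be bridges if they were on. (ii) If $m$ is off, R4 gives the factor $Q-3$ at $D_1$, and at $D_2$ only the rung survives. If $m$ is on, by R3 we get a combination of $t^{-4k}$, $t^{-2k}$ and $t^{2k}$.
\end{proof}

Suppose that, in some diagram, a band $z$ is attached to a band $x$. We may pull a piece of any other band $y$ to that place by an isotopy, and replace the attachment by a guard. We then say that {\it $z$ ends on $x$, guarded by $y$}. In the constant term of Lemma \ref{guard}(ii) the isotopy can be undone. So that term is $\varsigma$ times the original diagram.

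\smallbreak

We need one explicit computation. Let $\Gamma_k$ be the closed diagram of Figure \ref{fig}(b). The upper ends of $x$ and $z$ meet a band $s$ at a disc $w$. The bands $x,y,d$ meet at a disc $v_1$, and the bands $s,y,d$ meet at a disc $v_2$. Let $x,y,z,s$ be on, and write the value of $\Gamma_k$ as
$$
(Q-1)\,\xi_k\quad\text{if $d$ is off,}\qquad\qquad (Q-1)(Q-2)\,\zeta_k\quad\text{if $d$ is on.}
$$
By Lemma \ref{three}, applied to $\Gamma_k$ with $v_1$ removed, $\xi_k$ and $\zeta_k$ lie in $R$.

\begin{lemma}\label{gamma}
The element $\xi_k$ is a unit of $\R$ for $k\ne0$, and $\zeta_k$ is good for some $k\ne0$. Moreover,
$$
\alpha:=\xi_1-t(Q-2)\zeta_1=\varsigma\,(Q-2)(Q-3)(t-t^{-1})^2
$$
is a unit of $\R$.
\end{lemma}

\begin{proof}
Let $\Theta_k$ be the value of the diagram in which $z$ makes $k$ full twists with $y$ and is then attached to $x$. The states with $m$ off give $\varsigma\Theta_0$. If $m$ is on, only the rung survives at $D_1$. At $D_2$ we get either the factor $Q-3$, or a rung which forms a triangle with $w$. So these states give
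$$
(t^{-1}-1)\big[(Q-3)+(t-1)(Q-3)\big]\Theta_k=-\varsigma\,\Theta_k .
$$
Hence $\Gamma_k=\varsigma(\Theta_0-\Theta_k)$.

If $d$ is off, the two twisted bands are edges of a theta graph, and $\Theta_k=t^{-2k}(Q-1)(Q-2)$. Therefore $\xi_k=\varsigma(Q-2)(1-t^{-2k})$.

If $d$ is on, $\Theta_k$ is the trace of $k$ full twists and two rungs. By R3,
$$
\Theta_k=(Q-2)^2t^{-4k}+(Q-1)(Q-3)^2t^{-2k}+(Q^2-3Q+1)t^{2k}.
$$
So $\zeta_k$ is a Laurent polynomial in $t^k$ with constant term $\varsigma(Q-2)$, and Lemma \ref{generic} applies. Expanding, we find
$$
\Theta_1-\Theta_0=(Q-1)(Q-2)(t-t^{-1})(t-1-t^{-3}).
$$
Thus $\alpha=\varsigma(Q-2)(t-t^{-1})(t^2-t+t^{-1}-t^{-2})$, and the last factor equals $(t-t^{-1})(Q-3)$.
\end{proof}

We fix an integer $k_0\ne0$ such that $\zeta:=\zeta_{k_0}$ is good, and we put $\xi=\xi_{k_0}$.

\section{Cells}

We call a diagram with three legs {\it admissible} if, as an abstract surface, it is the union of two disjoint discs, one containing the first two legs and the other containing the third. This condition will ensure that no closed components are ever created.

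\begin{definition}\rm
A {\it cell} is an admissible diagram $W$ such that
$$
W(000)=1,\qquad W(101)=W(011)=0,\qquad \kappa(W):=W(111)\ \text{is good.}
$$
The first two legs form its {\it control}, and the third is its {\it free leg}. We put $F(W)=W(110)$. We call $\kappa(W)$ the {\it scalar} of $W$, and $\rho(W)=F(W)/\kappa(W)$ its {\it ratio}.
\end{definition}

So the control is in the same state on both sides of a cell, and if it is off then the free leg is off too. A half twist in the free leg multiplies $\kappa$ by $q^{\pm1}$. A half twist in the control multiplies both $F$ and $\kappa$ by $q^{\pm1}$.

\subsection{Examples}

\begin{enumerate}
\item[(i)] In the {\it lasso}, the free leg ends at a disc pierced once by the control. By R4, with a suitable sign, $F=Q-3$ and $\kappa=t-1$.

\item[(ii)] For $j\ne0$, the cell $L_j$ is a guard without $y$, in which $m$ carries $j$ half twists. Its control is $x$ and its free leg is $z$. When $x$ and $z$ are on, the states with $m$ off give $\varsigma$, and those with $m$ on give $-\varsigma q^j$, as in Lemma \ref{gamma}. Hence
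$$
\kappa(L_j)=\varsigma\,(1-q^j).
$$
Let $L_+=L_1$, and let $L_-$ be $L_{-1}$ with a half twist in the free leg, chosen so that $\kappa(L_-)=-\kappa(L_+)$.

\item[(iii)] Remove the disc $w$ from $\Gamma_{k_0}$, so that $x,s,z$ become legs. Replace $v_2$ by a lasso whose control is formed by $d$ and $s$, and whose free leg is $y$. If $s$ is off then $y$ is off, and if $x$ or $y$ is off then $z$ is off. So we obtain a cell, with scalar $(t-1)\zeta$.
\end{enumerate}

\subsection{Dividing}

\begin{proposition}\label{divide}
There is a good $\beta\in R$ with the following property. For all cells $U$ and $W$ there is a cell $\mathsf A(U,W)$ with scalar $\beta\kappa(U)\kappa(W)$ and ratio
$$
\frac{\rho(W)+\sigma(U)}{\beta\,\kappa(U)},
$$
where $\sigma(U)\in R$ depends only on $U$.
\end{proposition}

\begin{proof}
Attach the first leg of $W$ and its free leg $b$ to a new disc $v$, and give $v$ a new leg $i$. Let a band $a$ leave $v$ between $b$ and $i$, pass through $U$ as its control, and end on $i$, guarded by $b$. The legs of the new diagram are $i$, the second leg of $W$, and the free leg of $U$. It is admissible.

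If the third leg is on, then so are $a$, $i$ and $b$, and hence all the legs of $W$. If the first two legs are off, then everything is off. So the conditions at $000$, $101$ and $011$ hold.

At $110$, the state with $b$ off has $a$ off and contributes $F(W)$. The states with $b$ on contribute $\sigma(U)\kappa(W)$.

At $111$ we get $\beta\kappa(U)\kappa(W)$, where $\beta$ is the value obtained by replacing $U$ and $W$ with trivalent discs and turning their bands on. If the guard is replaced by an attachment, this diagram consists of a digon and a triangle. So the constant term of $\beta$ is $\varsigma(Q-2)(Q-3)$, and by Lemma \ref{generic} we can choose the guard so that $\beta$ is good.
\end{proof}

\subsection{Adding}

Given cells $W_1,W_2$, with scalars $\kappa_1,\kappa_2$ and ratios $\rho_1,\rho_2$, and given a sign, we replace the disc $w$ of $\Gamma_k$ by the {\it block} of Figure \ref{fig}(c). The controls of $W_1$ and $W_2$ are joined in series from $s$ to $z$. Their free legs $b_1,b_2$ are attached, together with $x$, to a disc $v$. A band $a$ leaves $v$ and ends on $b_1$, guarded by $b_2$. On the way, $a$ is the control of a cell $L_\pm$, whose free leg $a'$ is also attached to $v$.

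\begin{lemma}\label{block}
There are only two kinds of nonzero states. In the first, $x,z,s$ and the bands of the block are off, and the block and the guard $G_k$ have no effect. In the second, $x,y,z,s$ are on, and the block equals the disc $w$ multiplied by
$$
\kappa_1\kappa_2\,(\rho_1+\rho_2+\gamma_\pm\pm\eta).
$$
Here $\gamma_\pm,\eta\in R$ do not depend on $W_1,W_2$, and the term $\pm\eta$ comes from the states with $a'$ on. The terms $\rho_1,\rho_2$ come from states with $a$ and $a'$ off. The guard of $a$ can be chosen so that $\eta$ is good.
\end{lemma}

\begin{proof}
If $x$ or $y$ is off, then $z$ is off. If $z$ or $s$ is off, then both controls are off, and hence so are $b_1,b_2,a,a'$. Then $x$ is off, since otherwise it would be a bridge.

Now let $x,y,z,s$ be on. For the same reason, $b_1$ and $b_2$ are not both off. If exactly one of them is on, then $a$ and $a'$ are off, and we get $\kappa_1F(W_2)$ or $F(W_1)\kappa_2$. If both are on, we get $\kappa_1\kappa_2$ times a constant.

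The part of this constant with $a'$ on is proportional to $\kappa(L_\pm)$, so it has the form $\pm\eta$. Contracting two digons and a triangle, we see that the constant term of $\eta$ is $\varsigma\,\kappa(L_+)(Q-2)^2(Q-3)$. Lemma \ref{generic} concludes the proof.
\end{proof}

\begin{proposition}\label{add}
There are a good $\beta'\in R$ and an element $\gamma'\in R$ with the following property. For all cells $W_1,W_2$ there is a cell $\mathsf S(W_1,W_2)$ with
$$
\kappa=\beta'\kappa_1\kappa_2,\qquad F=-t+\kappa_1\kappa_2\big(\alpha(\rho_1+\rho_2)+\gamma'\big).
$$
\end{proposition}

\begin{proof}
Take $\Gamma_1$ with the block of sign $+$, and put in $d$ the half twist with factor $-t$. Cut $y$ between $v_1$ and the guard. The piece which enters the guard is the first leg, and the other piece is the second leg. Add a third leg which ends on the second one, guarded by $a'$. The diagram is admissible.

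If the third leg is on, then so are the second leg and $a'$. By Lemma \ref{block}, the first leg is then on as well. If all the legs are off, the same lemma gives the value $1$.

Consider $110$. The state of the first kind has $d$ on, and gives $-t$. In the states of the second kind with only one $b_i$ on, the new guard has no effect. Summing over the two states of $d$, they give
$$
\kappa_1\kappa_2(\rho_1+\rho_2)\big(\xi_1-t(Q-2)\zeta_1\big)=\kappa_1\kappa_2\,\alpha\,(\rho_1+\rho_2).
$$
The remaining states have $b_1$ and $b_2$ on, and give a constant multiple of $\kappa_1\kappa_2$.

At $111$ both $b_i$ are on, so the value is $\beta'\kappa_1\kappa_2$. As a function of the parameter of the new guard, $\beta'$ has constant term $\varsigma\alpha\eta$. So it can be made good.
\end{proof}

\section{The ring of differences}

The ratios in Propositions \ref{divide} and \ref{add} contain additive terms which we do not control. They disappear when we compare two cells with the same scalar.

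\begin{definition}\rm
A {\it pair} consists of two cells $W,W'$ with $\kappa(W)=\kappa(W')$. Its {\it difference} is $\rho(W)-\rho(W')$. We denote by $\D$ the set of all differences.
\end{definition}

Let $\M\subset\mathbb Q(t)$ be the multiplicative monoid generated by $-1$, by $q^{\pm1}$, and by the elements $1/(\beta\kappa(U))$, where $U$ runs over all cells. Let $\AA$ be the ring of finite sums of elements of $\M$. Since $\beta\in R$, this ring contains the inverse of every scalar. Examples (ii) and (iii) then give
\begin{equation}\label{contain}
\R\subset\AA,\qquad \zeta^{-1}\in\AA .
\end{equation}
For $x\in\AA$, let $\ell(x)$ be the least number of elements of $\M$ whose sum is $x$.

\begin{lemma}\label{length}
For every $x\in\AA$ we have $\lim_{j\to\infty}\ell(x^j)^{1/j}\le1$.
\end{lemma}

\begin{proof}
The function $\ell$ is a submultiplicative norm with integer values, so $(\AA,\ell)$ is a commutative Banach ring. By \cite[Theorem 1.3.1]{be}, the limit equals the maximum of $|x|$ over the multiplicative seminorms $|\cdot|$ on $\AA$ which are bounded by $\ell$. Every such seminorm is at most $1$ on $\M$. If it is non--archimedean, it is therefore at most $1$ on $\AA$.

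Suppose that it is archimedean. By Ostrowski's theorem, it is a positive power of the modulus of a ring homomorphism $\varphi:\AA\to\mathbb C$. We have $|\varphi(q)|=1$, since $q^{\pm1}\in\M$. As $1/(\beta\kappa(L_j))\in\M$, we also have
$$
|\varphi(\beta\varsigma)|\cdot|1-\varphi(q)^j|\ge1\qquad\text{for all $j\ge1$.}
$$
This is impossible, because the powers of a number of modulus $1$ come arbitrarily close to $1$.
\end{proof}

\begin{proposition}\label{ring}
Every element of $\AA$ is the difference of a pair. Moreover, any two elements of $\AA$ are the differences of two pairs with the same scalar.
\end{proposition}

\begin{proof}
The set $\D$ contains $0$. It is stable under $-1$, by exchanging the two cells, and under $q^{\pm1}$, by twisting both free legs. It is stable under $1/(\beta\kappa(U))$, by applying $\mathsf A(U,\cdot)$ to both cells. Hence $\M\D\subset\D$.

Put $\mu=\alpha/\beta'$. Applying $\mathsf S$ to two pairs, we obtain
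$$
\mu\,(\D+\D)\subset\D .
$$
Since $\alpha$ is a unit of $\R$, we have $\mu^{-1}\in\AA$.

Giving a lasso opposite half twists in its control and in its free leg multiplies $F$ by $q$ and leaves $\kappa$ unchanged. So $\D$ contains $\Delta=(q-1)(Q-3)/(t-1)$, which is a unit of $\R$.

By induction on $j$, it follows that $\mu^j\Delta\,y\in\D$ whenever $\ell(y)\le2^j$. Given $x\in\AA$, take $y=x\Delta^{-1}\mu^{-j}$. By Lemma \ref{length},
$$
\ell(y)\le\ell(x\Delta^{-1})\,\ell(\mu^{-j})\le2^j
$$
for large $j$. Hence $x\in\D$.

Finally, given $x_1,x_2\in\AA$, choose pairs $(W_i,W_i')$ with differences $x_i/\mu$. The three cells $\mathsf S(W_1,W_2)$, $\mathsf S(W_1',W_2)$ and $\mathsf S(W_1,W_2')$ have the same scalar. The ratio of the first exceeds those of the other two by $x_1$ and by $x_2$.
\end{proof}

\section{Switches and the proof of Theorem \ref{main}}

\subsection{Switches}

\begin{definition}\rm
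A {\it switch} of weight $\omega$ is an admissible diagram $Z$ with
$$
Z(000)=Z(110)=1,\qquad Z(101)=\omega,\qquad Z(011)=Z(111)=0 .
$$
\end{definition}

Thus, if the first leg of a switch is on, it continues either as the second leg or as the third, but never as both. The definition does not involve $\p$.

\begin{theorem}\label{switch}
There is a polynomial $h_0=(t^M-1)^{N_0}$ such that every element of $h_0R$ is a finite sum of weights of switches.
\end{theorem}

\begin{proof}
We first construct, for the fixed ideal $\p$, switches of weights $\omega$ and $-\omega$ with $\omega$ good.

Take $\Gamma_{k_0}$ with the block of sign $\pm$, and remove the disc $v_1$. The legs are $y,d,x$, in this order. Pull a piece of $a'$ next to $d$, and let it make $l$ full twists with $d$. The resulting diagram $Z$ is admissible. By Lemma \ref{block}, $Z(000)=Z(110)=1$ and $Z(011)=0$. The new twists matter only when $a'$ and $d$ are both on. Therefore
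\begin{eqnarray*}
Z(101)&=&\kappa_1\kappa_2\,\xi\,(\rho_1+\rho_2+\gamma_\pm\pm\eta),\\
Z(111)&=&\kappa_1\kappa_2\,\big(\zeta\,(\rho_1+\rho_2+\gamma_\pm)\pm\eta_l\big),
\end{eqnarray*}
where $\eta_l\in R$ and $\eta_0=\zeta\eta$. By R3, $\eta_l$ is a combination of $t^{-4l}$, $t^{-2l}$ and $t^{2l}$. So $\eta_0-\eta_l$ has the good constant term $\zeta\eta$, and we fix $l$ such that $\eta_0-\eta_l$ is good.

Now let $(W,W')$ be a pair with scalar $\kappa$ and difference $\Delta'$, and take
$$
W_1=\mathsf A(L_+,W),\qquad W_2=\mathsf A(L_-,W').
$$
With $\lambda=\beta\kappa(L_+)$, Proposition \ref{divide} gives
$$
\kappa_1\kappa_2=-\lambda^2\kappa^2,\qquad \rho_1+\rho_2=\frac{\Delta'+\sigma(L_+)-\sigma(L_-)}{\lambda}.
$$
By (\ref{contain}) and Proposition \ref{ring}, we can choose the pair so that
$$
\rho_1+\rho_2=-\gamma_\pm\mp\eta_l/\zeta,
$$
and we can do this with the same $\kappa$ for both signs of the block. Then $Z(111)=0$, and
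$$
Z(101)=\mp\lambda^2\kappa^2\,\xi\,(\eta_0-\eta_l)/\zeta .
$$
These are the two required weights. They lie in $R$ by Lemma \ref{three}, and outside $\p$.

Let $I$ be the set of finite sums of elements $\omega$ such that both $\omega$ and $-\omega$ are weights of switches. A half twist in the third leg multiplies a weight by $q^{\pm1}$, so $I$ is an ideal of $R$. We have shown that it is contained in no maximal ideal of $\R$. Hence it contains a product of polynomials $t^j-1$, and therefore some $(t^M-1)^{N_0}$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

We may assume that $12$ divides $M$, and we put $h=(t^M-1)^{N_0+3}$. If $r$ is a band attached to $T$, and $T_r$ is the result of the band move, we write
$$
\langle T;r\rangle=\delta\langle T_r\rangle-\langle T\rangle .
$$
This is $\delta$ times the class with the projector $f$ inserted in $r$. Every identity below comes from an identity with integral coefficients in the skein module of a ball. That module is free, so torsion in the skein module of $Y$ plays no role.

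\smallbreak
\noindent{\bf Step 1: sums of bands.}
Let $r_1,\dots,r_p$ be bands which start at the same place of a component $T_i$ and end on $T_i$. Let $Z_1,\dots,Z_p$ be switches, of weights $\omega_1,\dots,\omega_p$.

At the starting place we attach to $T_i$ a band which runs through the first two legs of $Z_1,\dots,Z_p$ in turn, and then ends at a disc. All of this lies in a small ball. We let the third leg of $Z_\nu$ follow $r_\nu$, and we attach it to $T_i$. As the switches are admissible, we have only attached discs to $T_i$, each along one arc. So the new tangle satisfies $T'\ge T$.

The last piece of the band through the switches is off, being a bridge otherwise. Go backwards from it. By the definition of a switch, either all the legs are off, or there is exactly one $\nu$ such that the band is on as far as $Z_\nu$ and continues there as the third leg. Therefore
\begin{equation}\label{sum}
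\langle T'\rangle=\langle T\rangle+\sum_\nu\omega_\nu\,\langle T;r_\nu\rangle .
\end{equation}
The same formula holds for every subtangle containing $T_i$, and the other subtangles are unchanged. By Theorem \ref{switch}, we can add in this way any combination of the classes $\langle T;r\rangle$ with coefficients in $h_0R$.

\smallbreak
\noindent{\bf Step 2: winding a band.}
Let a band $r$, carrying $f$, run through a ball parallel to one or two arcs. Let $J$ denote one positive full twist of $r$ around these arcs, and put
$$
\psi(J)=(J-t^{-2})(J-t),\qquad \phi(J)=(J-t^{-4})(J-t^{-2})(J-t^2).
$$
For one arc, R4 gives $\psi(J)=0$. If that arc is deleted, then $J=1$.

For two arcs, write their identity as $f+e/\delta$. By R3, $\phi(J)$ kills the first term, while $J=1$ on the second. Hence $\phi(J)$ performs the band move $e$ on the two arcs, with the factor $\phi(1)/\delta$, and $r$ passes freely.

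\smallbreak
\noindent{\bf Step 3: isolating one subtangle.}
After an isotopy of $T$, each band move leading from $T_S$ to $X_{S,j}$ consists in inserting $e$ in a small ball which meets $T$ in two arcs of $T_S$. By general position, all these balls may be taken disjoint.

For each $S$, choose a component $i_S\in S$. For every other component $i$, choose a further small ball meeting $T$ in one arc of $T_i$. Take a short untwisted band $r_S$ on the component $i_S$, whose band move splits off a trivial circle, so that $\langle T;r_S\rangle=(Q-1)\langle T\rangle$. Move it by an isotopy so that it passes through all the balls belonging to $S$. Denote by $J_B$ and $J_i$ its twists in these balls, and put
$$
\Psi_{S,j}=\prod_{B}\phi(J_B)\ \prod_{i\notin S}\psi(J_i)\prod_{i\in S\setminus\{i_S\}}\big(\psi(1)-\psi(J_i)\big),
$$
where $B$ runs over the $u'\le u$ balls belonging to $X_{S,j}$. Each monomial of $\Psi_{S,j}$ describes a band, so $\Psi_{S,j}$ is a combination of bands with coefficients in $R$.

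Evaluate this combination on a subtangle $T_{S'}$ containing the component $i_S$. If $S'\ne S$, one of the last two products vanishes, by Step 2. This is a local identity, valid whatever lies outside the ball in question. If $S'=S$, we obtain
$$
\pm A^{e_{S,j}}\,\varpi_{S,j}\,\langle X_{S,j}\rangle,\qquad
\varpi_{S,j}=\Big(\frac{\phi(1)}{1+t}\Big)^{u'}\psi(1)^{n-1}(Q-1).
$$
The power of $A$ accounts for $\delta=-A^2(1+t)$ and for the framing. The polynomial $\varpi_{S,j}$ divides $(t^{12}-1)^{3(u+n)}$. Therefore $h^{u+n}/\varpi_{S,j}\in h_0R$.

\smallbreak
\noindent{\bf Step 4: conclusion.}
For each $S$, apply Step 1 to the combination of bands
$$
\sum_j\pm\, g_{S,j}\,\frac{h^{u+n}}{\varpi_{S,j}}\,\Psi_{S,j},
$$
with the signs found in Step 3. Do this inside a thin neighbourhood of $r_S$ and of its balls. These neighbourhoods are disjoint for different $S$. Let $T'$ be the result of all the modifications.

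Consider $T'_S$. The modification made for a set $S''\ne S$ is either deleted together with its component, or has no effect on the class, by (\ref{sum}) and Step 3. The modification made for $S$ adds exactly $h^{u+n}\sum_jg_{S,j}A^{e_{S,j}}\langle X_{S,j}\rangle$.

Finally, suppose that $T$ is an oriented link in $S^3$. The two edges of every band that we attached are oppositely oriented, and every half twist came with a compensating curl. So framings and linking numbers are unchanged. \qed

\vskip .6cm

\noindent{\bf Remark}: The theorem leaves two questions open. First, we have not computed $M$ and $N$, and we do not determine the relations which do hold at the $M$--th roots of unity. Secondly, the proof does not extend as it stands to the Homflypt polynomial, and hence to $\mathcal F$ itself. In that skein theory three bands which are on span a space of dimension two, so Lemma \ref{three} fails and the scalar of a cell becomes a vector.

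\end{document}
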